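\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\rpk}{\mathbb{RP}^2}
\newcommand{\cpk}{\mathbb{CP}^2}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\wE}{\widetilde{E}}
\newcommand{\hH}{\widehat{H}}

\begin{document}

\title[Surfaces with knot group $\ZZ_2$]{The classification of nonorientable surfaces with knot group $\ZZ_2$ in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally flat nonorientable surface in $S^4$ with knot group $\ZZ_2$ is shown to be determined, up to topological isotopy, by the intersection form of its double branched cover. Consequently every smooth surface with this knot group is topologically unknotted, whatever its genus and normal Euler number. The classification extends to all closed simply connected four-manifolds, and to surfaces in the four-ball bounded by an arbitrary knot.
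\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The four-sphere contains two unknotted real projective planes $P_+$ and $P_-$. They are mirror images of each other, with normal Euler numbers $2$ and $-2$. A closed nonorientable surface in $S^4$ is called (topologically) \emph{unknotted} if it is ambiently isotopic to a connected sum of copies of $P_\pm$. The complement of such a surface has fundamental group $\ZZ_2=\ZZ/2\ZZ$. Any connected, nonorientable, locally flat surface with this property is called a \emph{$\ZZ_2$-surface}.

The double cover of $S^4$ branched along a $\ZZ_2$-surface $F\cong h\rpk$ is simply connected. Its intersection form $\Lambda(F)$ is odd and unimodular, of rank $h$ and signature $-e/2$, where $e$ is the normal Euler number of $F$. Thus $|e|\le 2h$, and $\Lambda(F)$ is definite exactly in the \emph{extremal} case $|e|=2h$.

Finashin, Kreck and Viro \cite{FKV} found smooth $\ZZ_2$-surfaces with $h=10$ which are topologically but not smoothly isotopic. The genus was lowered to six by Finashin \cite{F}, to five by Mati\'c, \"Ozt\"urk, Reyes, Stipsicz and Urz\'ua \cite{MORSU}, and, by different methods, to one by Miyazawa \cite{Miy}. Each of these results has a smooth half, which comes from gauge theory, and a topological half, which is a special case of the classification problem for $\ZZ_2$-surfaces.

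That problem has been solved only in part. Lawson \cite{Law} treated the projective plane, and Kreck \cite{Kreck} studied higher genus by modified surgery. Conway, Orson and Powell \cite[Theorem~A]{COP} proved that a $\ZZ_2$-surface is unknotted if $|e|<2h$ or $h\le 3$, and Pencovitch \cite{Pen} added $h=4,5$. Recently Conway and Galvin \cite{CG} realized non-diagonalizable definite forms by extremal $\ZZ_2$-surfaces, which are therefore knotted and non-smoothable. These results do not decide whether a \emph{smooth} extremal $\ZZ_2$-surface with $h\ge 6$ can be topologically knotted, nor whether there are invariants other than $\Lambda(F)$. We give the complete classification.

\begin{thm}\label{thm:main}
The assignment $F\mapsto\Lambda(F)$ is a bijection from the topological isotopy classes of $\ZZ_2$-surfaces in $S^4$ to the isometry classes of odd unimodular symmetric bilinear forms over $\ZZ$.
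\end{thm}

The new part is injectivity. The realization of definite forms goes back to \cite{CG}, and we include a short, different proof. Together with Donaldson's diagonalization theorem, the classification settles the topological unknotting problem for smooth nonorientable surfaces.

\begin{cor}\label{cor:smooth}
Every smooth $\ZZ_2$-surface in $S^4$ is topologically unknotted. So is every locally flat $\ZZ_2$-surface with $h\le 8$.
\end{cor}

\begin{proof}
Every diagonal unimodular form belongs to an unknotted surface, so by Theorem~\ref{thm:main} it suffices to diagonalize $\Lambda(F)$. An odd unimodular form is diagonalizable if it is indefinite or has rank at most $8$, see \cite{CS}. If $F$ is smooth, then so is its branched cover, and a definite $\Lambda(F)$ is diagonalizable by \cite{Don}.
\end{proof}

\begin{rem}
The bound $h\le 8$ is sharp. By the tables of definite lattices in \cite{CS}, there are exactly two $\ZZ_2$-surfaces with $h=9$ and $e=18$, and exactly $665$ with $h=25$ and $e=50$. In each case only the unknotted one is smoothable.
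\end{rem}

Our argument applies to $\ZZ_2$-surfaces in any closed, oriented, simply connected four-manifold $M$. In this generality one has to record the action of the covering involution $T$ on $\Lambda(F)$, which for $M=S^4$ is $-1$, and the Kirby--Siebenmann invariant $\ks(M)$.

\begin{thm}\label{thm:general}
Let $F\subset M$ and $F'\subset M'$ be $\ZZ_2$-surfaces in closed, oriented, simply connected four-manifolds. There is an orientation preserving homeomorphism $(M,F)\to(M',F')$ if and only if $\ks(M)=\ks(M')$ and there is a $T$-equivariant isometry $\Lambda(F)\to\Lambda(F')$.
\end{thm}

This is the analogue of Freedman's classification \cite{Fr} for locally linear involutions whose fixed set is a connected nonorientable surface with simply connected complement. No stabilization or indefiniteness is assumed. We deduce it from the more precise Theorem~\ref{thm:precise}. That theorem also determines which homeomorphisms $F\to F'$ extend to the ambient manifolds, and it covers surfaces in $D^4$ with any boundary knot. (Knots of determinant one were considered in \cite{COP}.)

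Our constructions use the disk embedding theorem, so they give no smooth isotopies. In particular, they do not address the question of \cite{MORSU} whether every exotic $\rpk\subset S^4$ is the sum of $P_\pm$ and a knotted sphere. We also leave open the existence statement corresponding to Theorem~\ref{thm:general}.

\begin{question}
Which unimodular forms with involution arise from $\ZZ_2$-surfaces in a given simply connected four-manifold?
\end{question}

The proof is modelled on Wall's argument \cite{Wall} that simply connected four-manifolds with isometric forms are $h$-cobordant; see \cite{Sun} for a related use of concordances of surfaces. The graph of an isometry $\Lambda(F)\to\Lambda(F')$ is a Lagrangian in the form of $F\#\overline{F'}$. We kill it by compressing this surface along embedded disks, or \emph{membranes}, and the trace of the compressions is a concordance from $F$ to $F'$ whose exterior is an $s$-cobordism. The key point is that a one-sided curve disjoint from the boundary of a membrane supplies both a dual sphere and a way to cancel its self-intersection number. The only earlier unknotting result we use is that for the Klein bottle with $e=0$.

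Section~\ref{sec:homology} relates curves on the surface to the homology of the branched cover. Membranes are constructed in Section~\ref{sec:membranes} and the cobordism in Section~\ref{sec:cobordism}. Section~\ref{sec:proof} contains the proofs of the theorems above and two further applications.

\section{Homology of the branched cover}\label{sec:homology}

Manifolds are compact and topological, those of dimension four and five are oriented, and submanifolds are locally flat. For existence and uniqueness of normal bundles of surfaces, transversality and generic immersions we refer to \cite[Chapters 8 and 9]{FQ} and \cite{KPRT}.

Let $M$ be a simply connected four-manifold with $\partial M$ empty or equal to $S^3$. A \emph{$\ZZ_2$-surface} in $M$ is a connected, nonorientable, properly embedded surface $F$ with $\pi_1(M-F)\cong\ZZ_2$. If $\partial M=S^3$ we require $\partial F$ to be a knot. The group $\pi_1(M-F)$ is generated by a meridian.

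Let $E$ be the exterior of $F$, let $X$ be the double branched cover, and let $T$ be the covering involution. We identify $F$ with the fixed set of $T$. Its exterior $\wE\subset X$ is the universal cover of $E$. Hence $X$ is simply connected and $\pi_2(E)=H_2(\wE)$. We write $\Lambda=\Lambda(F)$ for $H_2(X;\ZZ)$ with its intersection form and the action of $T$. The equivariant intersection number in $E$ is
\[
\lambda(a,b)=a\cdot b+(a\cdot Tb)\,T\ \in\ \ZZ[\ZZ_2],
\]
where the products are taken in $\wE$. The same formula applies if $a$ is a properly immersed disk with a chosen lift.

Let $\ZZ_-$ denote $\ZZ$ with $T=-1$, and put
\[
\hH(\Lambda)=\ker(1+T)/\im(1-T).
\]
This is a $\ZZ_2$-vector space. If $Tv=-v$, then $v\cdot(1-T)a=2\,v\cdot a$, so the intersection form induces a $\ZZ_2$-valued form on $\hH(\Lambda)$.

For a $1$-cycle $\gamma$ in $F$, choose a $2$-chain $D$ in $X$ with $\partial D=\gamma$. Then $D-TD$ is a cycle, and adding a cycle $a$ to $D$ changes it by $(1-T)a$. If $\gamma$ bounds in $F$, we may take $D\subset F$ and get zero. We obtain a homomorphism
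\[
\nu\colon H_1(F;\ZZ_2)\longrightarrow\hH(\Lambda),\qquad \nu(\gamma)=[D-TD],
\]
a version of the Viro homomorphism of real algebraic geometry \cite{DIK}. Note that \emph{every} representative of $\nu(\gamma)$ is the class of $D-TD$ for some choice of $D$. The next two lemmas collect standard facts.

\begin{lem}\label{lem:viro}
Let $h=\dim H_1(F;\ZZ_2)$.
\begin{enumerate}
\item If $M$ is closed, then $\Lambda\cong\ZZ_-^{\,h}\oplus\ZZ[\ZZ_2]^{\,b_2(M)}$ as a module.
\item The map $\nu$ is an isomorphism, and $\nu(\gamma)\cdot\nu(\gamma')\equiv\gamma\cdot\gamma'\pmod 2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A lattice with an involution is a direct sum of $t$ trivial modules $\ZZ$, $c$ copies of $\ZZ_-$ and $b$ copies of $\ZZ[\ZZ_2]$. For a locally linear involution with fixed points on a closed simply connected four-manifold, the mod $2$ Betti numbers of the fixed set satisfy $\beta_0+\beta_2=t+2$ and $\beta_1=c$, see \cite[Section~2]{Ed}. Hence $t=0$ and $c=h$. The invariant sublattice then has rank $b$, so $b=b_2(M)$.

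(2) Let $\gamma,\gamma'$ be transverse curves in $F$. Choose vector fields normal to $F$ in $X$ along the two curves, nowhere zero and linearly independent at the crossings. Let $D,D'$ be generic singular surfaces which leave $F$ along these fields. Near $\gamma$ the cycle $D-TD$ is a line subbundle of the normal bundle of $F$, and likewise for $\gamma'$. So on $F$ the two cycles meet exactly at $\gamma\cap\gamma'$, and they do so transversely. Their other intersection points are permuted freely by $T$. This proves the congruence, which implies that $\nu$ is injective.

If $M$ is closed, then $\dim\hH(\Lambda)=h$ by (1), so $\nu$ is bijective. Otherwise consider the double of $(M,F)$, which is a closed $\ZZ_2$-surface by the Seifert--Van Kampen theorem. Its lattice contains $\Lambda\oplus\Lambda$ with odd index $|H_1(\partial X)|$. Therefore $2\dim\hH(\Lambda)=2h$, and again $\nu$ is bijective.
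\end{proof}

In particular, for $M=S^4$ we have $T=-1$ and $\nu\colon H_1(F;\ZZ_2)\cong\Lambda/2\Lambda$. The form is odd because $F$ contains a one-sided curve.

\begin{lem}\label{lem:exterior}
Suppose that $M$ is closed.
\begin{enumerate}
\item A class $u\in\Lambda$ comes from $\pi_2(E)$ if and only if $u\cdot Tu$ is even.
\item The natural map $\pi_2(E)\to H_2(M)$, $a\mapsto\bar a$, is onto, and $\bar a\cdot\bar b=a\cdot b+a\cdot Tb$.
\end{enumerate}
\end{lem}

\begin{proof}
The normal bundle of $F$ is nonorientable, so both $H_2(X,\wE)$ and $H_2(M,E)$ are $\ZZ_2$, generated by a normal disk. Thus $u$ comes from $H_2(\wE)$ exactly when its mod $2$ intersection number with $F$ vanishes. By Arnold's lemma (see \cite{DIK}) this number is $u\cdot Tu$ mod $2$: for a generic representative $U$, the points of $U\cap TU$ off $F$ come in pairs.

For (2), the map $H_2(M,E)\to H_1(E)$ is an isomorphism, so $H_2(E)\to H_2(M)$ is onto. Also $\pi_2(E)\to H_2(E)$ is onto, since $H_2(\ZZ_2;\ZZ)=0$. The formula follows by lifting intersection points.
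\end{proof}

\section{Construction of membranes}\label{sec:membranes}

Let $f$ be a generically immersed sphere or disk in $E$. Its self-intersection number $\mu(f)=\mu_1+\mu_TT\in\ZZ[\ZZ_2]$ counts the double points with their signs and group elements. A cusp homotopy changes $\mu_1$ by $\pm1$ and preserves $\mu_T$. Tubing $f$ to a sphere $r$ gives an immersion with self-intersection number $\mu(f)+\mu(r)+\lambda(f,r)$. For a sphere we have $\lambda(f,f)=2\mu(f)+e(f)$, where $e(f)$ is the normal Euler number. Hence a class $a\in\pi_2(E)$ with $\lambda(a,a)=0$ is represented by an immersed sphere with $\mu=0$ and trivial normal bundle.

We use the disk embedding theorem in the following form.

\begin{thm}[\cite{FQ, PRT, KPRT}]\label{thm:embedding}
Let $E$ be a connected oriented four-manifold with $\pi_1(E)\cong\ZZ_2$. Let $f$ be a generically immersed sphere or proper disk in $E$ with $\mu(f)=0$, and let $g\in\pi_2(E)$ satisfy $\lambda(f,g)=1$. Suppose that one of the following holds:
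\begin{enumerate}
\item the image of $g$ in $H_2(E)$ has even square;
\item the double points of $f$ are paired by framed Whitney disks with disjointly embedded boundaries, whose interiors meet $f$ transversely in an even total number of points.
\end{enumerate}
Then $f$ is homotopic, relative to its boundary, to an embedding, and removing this embedded surface does not change $\pi_1(E)$.
\end{thm}

Both cases are contained in \cite[Theorems 1.2 and 1.6]{KPRT}: finite groups are good, and either hypothesis makes the Kervaire--Milnor invariant vanish. The embedding obtained there has an immersed geometrically dual sphere, which gives the assertion about $\pi_1$.

Next we describe the neighborhood of a membrane. For $k\in\ZZ$ let
\begin{align*}
B&=\{(z,w)\in\mathbb{C}^2 : |z|\le2,\ |w|\le1\},\\
A_k&=\{(e^{i\theta},te^{ik\theta/2}) : \theta\in\mathbb{R},\ -1\le t\le1\},\\
\Delta_0&=\{(z,0) : |z|\le 1\}.
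\end{align*}
The surface $A_k$ is an unknotted band with $k$ half twists, pushed into the ball $B$. Thus $A_0$ is an annulus bounded by the two-component unlink, and the pairs $(B,A_{\pm1})$ are the two punctured unknotted projective planes.

The double cover of $B$ branched along $A_k$ is a disk bundle over the sphere which covers $\Delta_0$. Along the equator, the product framings of the two hemispheres differ by the reflections $w\mapsto e^{ik\theta}\bar w$. This sphere therefore has self-intersection $\pm k$.

\begin{prop}\label{prop:membrane}
Let $F\subset S^4$ be a $\ZZ_2$-surface, and let $\gamma\subset F$ be a simple closed curve whose complement is connected and nonorientable. Let $v\in\Lambda(F)$ be a primitive class representing $\nu(\gamma)$. Then there is an embedding $B\subset S^4$ such that
\begin{enumerate}
\item $B\cap F=A_k$ is a neighborhood of $\gamma$ in $F$, and $|k|=|v\cdot v|$;
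\item the sphere covering $\Delta_0$ represents $\pm v$;
\item $\pi_1\bigl(S^4-(F\cup\operatorname{int}B)\bigr)\cong\ZZ_2$, generated by a meridian of $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a one-sided curve $\delta\subset F-\gamma$.

\emph{Step 1: an immersed disk.} Choose a chain $D$ with $\partial D=\gamma$ and $[D-TD]=v$. By excision $H_2(X,F)\cong H_2(\wE,\partial\wE)$. The boundary of the class corresponding to $D$ projects to $[\gamma]\in H_1(F;\ZZ)$. It therefore differs from a section of the circle bundle $\partial\wE\to F$ over $\gamma$ by a multiple of the fiber, and so it is itself represented by a section $\widetilde\gamma$ over $\gamma$.

Since $\wE$ is simply connected, the relative class is represented by a singular disk $\widetilde f$ in $\wE$ with boundary $\widetilde\gamma$. Its projection $f$ to $E$ is bounded by a section of $\partial E\to F$ over $\gamma$, and we may assume that $f$ is a generic immersion. If $g\in\pi_2(E)$ has image $w\in\Lambda$ and $\lambda(f,g)=p+qT$, then
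\begin{equation}\label{eq:difference}
p-q=(\widetilde f-T\widetilde f)\cdot g=v\cdot w.
\end{equation}

\emph{Step 2: a rim torus.} As $F-\gamma$ is connected, there is a loop $\beta$ in $F$ crossing $\gamma$ exactly once. After inserting a detour around $\delta$ if necessary, $\beta$ preserves orientation. The circle bundle $\partial\wE\to F$ pulled back along $\beta$ is then a torus, which defines a class $r\in H_2(\wE)=\pi_2(E)$.

The involution rotates the fibers, so $Tr=r$. The torus bounds a singular solid torus in $X$, so $r$ maps to zero in $\Lambda$, and $\lambda(r,a)=0$ for all $a\in\pi_2(E)$. Finally, the torus meets $\widetilde\gamma$ once. With the appropriate orientation we therefore have
\[
\lambda(f,r)=1+T.
\]
Represent $\pm r$ by immersed spheres with $\mu=0$. Tubing $f$ to one of them changes $\mu_T(f)$ by $\pm1$ and does not change the class of the lifted disk in $H_2(X,F)$. In this way we arrange $\mu_T(f)=0$. Cusp homotopies then give $\mu(f)=0$.

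\emph{Step 3: a dual sphere.} Since $v$ is primitive, there is $w_0\in\Lambda$ with $v\cdot w_0=1$. Let $z_0$ represent $\nu(\delta)$. By Lemma~\ref{lem:viro}, $z_0\cdot z_0$ is odd and $z_0\cdot v$ is even. Hence $z=z_0-(z_0\cdot v)w_0$ is orthogonal to $v$ and has odd square. One of $w_0$ and $w_0+z$ has even square; call it $w$.

By Lemma~\ref{lem:exterior}, $w$ comes from some $g_0\in\pi_2(E)$. By \eqref{eq:difference} we have $\lambda(f,g_0)=1+q(1+T)$ for some $q\in\ZZ$. Thus $g=g_0-qr$ satisfies $\lambda(f,g)=1$. Its image in $H_2(E)$ has square zero, because $E\subset S^4$. Theorem~\ref{thm:embedding}(1) now gives an embedded disk $\Delta\subset E$, homotopic to $f$ relative to the boundary, with $\pi_1(E-\Delta)\cong\ZZ_2$.

\emph{Step 4: the ball.} The normal disk bundle of $F$ over a band neighborhood of $\gamma$ is a copy of $S^1\times D^3$. The normal bundle of $\gamma$ in $S^4$ splits into three line bundles: the line $\ell$ tangent to $F$, the radial direction towards $\partial\Delta$, and a third line $\ell'$. A tubular neighborhood $\Delta\times D^2\subset E$ is a $2$-handle attached to $S^1\times D^3$ along $\partial\Delta$, and its product framing trivializes $\ell\oplus\ell'$.

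Suppose that $\ell$ makes $k$ half turns in this trivialization. Then the union of $S^1\times D^3$ and the $2$-handle is the model $(B,A_k)$, where $\Delta_0$ is the union of $\Delta$ and the radial annulus. By construction the sphere over $\Delta_0$ represents $\pm v$, so $|k|=|v\cdot v|$. The complement of $F\cup\operatorname{int}B$ is homotopy equivalent to $E-\Delta$, which gives (3).
\end{proof}

The surjectivity in Theorem~\ref{thm:main} is a first consequence; compare \cite{CG}.

\begin{cor}\label{cor:existence}
Every odd unimodular form $Q$ is isometric to $\Lambda(F)$ for some $\ZZ_2$-surface $F\subset S^4$.
\end{cor}

\begin{proof}
For one choice of sign, $Q\oplus\langle\pm1\rangle$ is indefinite. It is then diagonalizable, so it equals $\Lambda(G)$ for an unknotted surface $G$. Let $v$ generate the last summand, and represent the nonzero class $\nu^{-1}(v)$ by a simple closed curve $\gamma$. This curve is one-sided, so $G-\gamma$ is connected. Since $Q$ is odd, $v$ is not characteristic. Thus $\gamma$ is not dual to $w_1(G)$, and $G-\gamma$ is nonorientable.

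Apply Proposition~\ref{prop:membrane}, and replace $A_{\pm1}\subset B$ by a trivial disk. By (3) and the Seifert--Van Kampen theorem the result is a $\ZZ_2$-surface $F$. We have $G=F\#P_\pm$ for one of the two signs, and $\Lambda(F)=v^\perp=Q$.
\end{proof}

\section{Construction of the cobordism}\label{sec:cobordism}

In this section $G$ is a $\ZZ_2$-surface in a closed simply connected four-manifold $N$. We write $E$ for its exterior, $Y$ for its double branched cover, and $\Lambda=H_2(Y)$. The pair $(N,G)$ will be simplified by two kinds of surgery. The first requires spheres in $E$, and is needed only when $N\neq S^4$.

\begin{lem}\label{lem:sphere}
Suppose that $\sigma(N)=0$ and $\ks(N)=0$. Let $x\in\Lambda$ be such that $x$ and $Tx$ span a primitive isotropic sublattice of rank two. Then there is an embedded sphere $S\subset E$ with trivial normal bundle, whose lifts represent $x$ and $Tx$, such that $\pi_1(E-S)\cong\ZZ_2$.
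\end{lem}

\begin{proof}
Since $x\cdot x=x\cdot Tx=0$, Lemma~\ref{lem:exterior} gives an immersed sphere $f$ in $E$, with $\mu(f)=0$ and trivial normal bundle, one of whose lifts represents $x$. Let $\bar x\in H_2(N)$ be the class of $f$.

By unimodularity there is $y\in\Lambda$ with $y\cdot x=1$ and $y\cdot Tx=0$. By Lemma~\ref{lem:viro}, a one-sided curve in $G$ gives a class $z_0$ of odd square with $Tz_0=-z_0$. The class $z=z_0-(z_0\cdot x)(1-T)y$ has the same two properties, and it is orthogonal to $x$ and $Tx$. After adding $z$ to $y$ if necessary, $y\cdot Ty$ is even. Then $y$ comes from a class $g\in\pi_2(E)$ with $\lambda(f,g)=1$. If $\bar g\cdot\bar g$ is even, Theorem~\ref{thm:embedding}(1) finishes the proof. So assume that it is odd.

Suppose first that some $\bar a\in H_2(N)$ has odd square and is orthogonal to $\bar x$. Lift it to $a\in\pi_2(E)$ by Lemma~\ref{lem:exterior}(2). Then $\lambda(f,a)=m(1-T)$ for some $m\in\ZZ$. The class $g'=g+a-m(1-T)g$ satisfies $\lambda(f,g')=1$, and its image $\bar g+\bar a$ has even square. Again Theorem~\ref{thm:embedding}(1) applies.

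If there is no such $\bar a$, then $\bar x$ is characteristic, because $H_2(N)=\bar x^\perp\oplus\ZZ\bar g$ as a group. The orthogonal complement of $\langle\bar x,\bar g\rangle$ is even and unimodular of signature zero. As $\ks(N)=0$, Freedman's theorem \cite{Fr, FQ} identifies $N$ with the connected sum of the twisted $S^2$-bundle over $S^2$ and copies of $S^2\times S^2$, in such a way that $\bar x$ is the class of a fiber of the twisted bundle. So $f$ is homotopic in $N$ to an embedding.

Pair the double points of $f$ by framed Whitney disks in $E$ with disjointly embedded boundaries. The parity of the number of intersections of their interiors with $f$ is the Kervaire--Milnor invariant of the characteristic sphere $f$ in $N$. This invariant depends only on the homotopy class of $f$ in $N$ and vanishes for an embedding; see \cite[Section~10.8]{FQ} and \cite{KPRT}. Hence Theorem~\ref{thm:embedding}(2) applies.
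\end{proof}

Each of the two surgeries is associated with a primitive, isotropic, $T$-invariant sublattice $A\subset\Lambda$. It produces a cobordism of pairs $(U,C_0)$ from $(N,G)$ to a new pair $(N_1,G_1)$.

\smallskip
\emph{Surgery on a sphere.} In the situation of Lemma~\ref{lem:sphere}, let $A=\langle x,Tx\rangle$. Attach a $3$-handle to $N\times I$ along $S$, and let $C_0=G\times I$.

\smallskip
\emph{Compression.} Let $N=S^4$, apply Proposition~\ref{prop:membrane} to a curve $\gamma$ and a class $v$ with $v\cdot v=0$, and let $A=\langle v\rangle$. Cap off $A_0\subset B$ by two trivial disks in a second ball $B'$. The result is an unknotted sphere in $B\cup B'$, which we regard as the boundary of the standard pair $(D^5,D^3)$. Glue this pair to $(N,G)\times I$ along $(B,A_0)\times\{1\}$. Then $C_0$ is $G\times I$ with a $2$-handle attached along $\gamma$, and $G_1\subset S^4$ is obtained by compressing $G$.

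\begin{lem}\label{lem:surgery}
In both cases the following hold.
\begin{enumerate}
\item $N_1$ is simply connected, $G_1$ is a $\ZZ_2$-surface, and $\pi_1(U-C_0)\cong\ZZ_2$ is generated by a meridian.
\item The double branched cover of $(U,C_0)$ is obtained from $Y\times I$ by attaching $3$-handles along spheres representing a basis of $A$. In particular $\Lambda(G_1)=A^\perp/A$.
\item Let $\delta$ be a $1$-cycle in $G$ outside the surgery region, and let $u\in A^\perp$ represent $\nu(\delta)$. Then the image of $u$ in $A^\perp/A$ represents $\nu(\delta)$ for the surface $G_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The complement of $G$ and the surgery region in $N$ has fundamental group $\ZZ_2$. To obtain $N_1-G_1$ we glue in $D^3\times S^1$ or the complement of two trivial disks in $B'$. To obtain $U-C_0$ from $(N-G)\times I$ we attach a $3$-handle, or we attach $D^5-D^3$ along $B-A_0$. Each time the gluing region includes into the new piece by an isomorphism on $\pi_1$. So the group remains $\ZZ_2$, generated by a meridian, and $N_1$ is simply connected. After a compression, $G_1$ is connected and nonorientable because $G-\gamma$ is.

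(2) This is clear for surgery on a sphere. For a compression, the branched cover of $(D^5,D^3)$ is a $5$-ball. Its boundary is the union of the cover $S^2\times D^2$ of $B$ and the cover $D^3\times S^1$ of $B'$. It is therefore a $3$-handle attached along the sphere over $\Delta_0$.

(3) Write $u=[D-TD]$ with $\partial D=\delta$. It suffices to choose $D$ disjoint from the attaching spheres in $Y$, since the same chain then computes $\nu(\delta)$ for $G_1$. By the Thom isomorphism, this is possible once $D$ has intersection number zero with each of these spheres. For a compression we have $0=u\cdot v=2\,D\cdot v$. For surgery on a sphere we have $0=u\cdot x=D\cdot x-D\cdot Tx$. Take $y$ with $y\cdot x=1$ and $y\cdot Tx=0$, and subtract $(D\cdot x)(y+Ty)$ from $D$. This makes both intersection numbers vanish and leaves $D-TD$ unchanged.
\end{proof}

By a \emph{nonorientable handlebody} we mean a solid Klein bottle with finitely many $1$-handles attached.

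\begin{prop}\label{prop:bounding}
Suppose that $\ks(N)=0$, and let $G$ be identified with the boundary of a nonorientable handlebody $C$. Let $L\subset\Lambda$ be a $T$-invariant sublattice with $L=L^\perp$ such that
\begin{enumerate}
\item[(a)] $L$ is a direct sum of copies of $\ZZ_-$ and $\ZZ[\ZZ_2]$;
\item[(b)] for every $\delta$ in the kernel of $H_1(G;\ZZ_2)\to H_1(C;\ZZ_2)$, the class $\nu(\delta)$ has a representative in $L$.
\end{enumerate}
Then $(N,G)$ bounds a pair $(W,C)$, in which $C$ has a normal bundle, with the following properties. The group $\pi_1(W-C)\cong\ZZ_2$ is generated by a meridian. The double branched cover $Z$ of $(W,C)$ satisfies $H_i(Z,Y)=0$ for $i\ne3,5$, and $\partial\colon H_3(Z,Y)\to\Lambda$ is an isomorphism onto $L$.
\end{prop}

\begin{proof}
We use induction on the rank of $L$. By uniqueness of normal bundles of surfaces, all gluing maps below can be taken to respect normal bundles.

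The invariant part of $L\otimes\QQ$ is a Lagrangian in the invariant part of $\Lambda\otimes\QQ$, which is $H_2(N;\QQ)$ with its form rescaled. Hence $\sigma(N)=0$, and $b_2(N)$ is twice the number of free summands of $L$. If there is no free summand, then $N$ is homeomorphic to $S^4$ by \cite{Fr}. There are three cases.

\emph{Case 1: $N=S^4$ and $C$ is a solid Klein bottle.} The form $\Lambda$ has rank two and signature zero, so $G$ is a Klein bottle with $e=0$. By \cite[Theorem~A]{COP} it is the unknotted surface $P_+\#P_-$. It bounds the pair $(B,A_1)\times I$, whose complement has fundamental group $\ZZ_2$. Every homeomorphism of the Klein bottle extends over the solid Klein bottle, so we may identify $A_1\times I$ with $C$ relative to $G$.

The branched cover $Z$ is the product of a punctured $\cpk$ and an interval. It has the required relative homology, and $H_3(Z,Y)$ maps isomorphically to one of the two Lagrangians of $\Lambda=\langle1\rangle\oplus\langle-1\rangle$. If this is not $L$, we reglue by the following homeomorphism of $(S^4,P_+\#P_-)$. It is supported in the neck $S^3\times I$ of the connected sum, and it rotates $S^3\times\{t\}$ about the unknot through the angle $2\pi t$. One of its lifts is the identity on one summand of $Y$ and $T$ on the other, so it exchanges the two Lagrangians.

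\emph{Case 2: $N=S^4$ and $C$ has at least one $1$-handle.} Let $\gamma$ be the boundary of the cocore of that handle, and let $C_1$ be the nonorientable handlebody obtained by cutting along the cocore. Then $G-\gamma$ is connected and nonorientable. By (b), $\nu(\gamma)$ has a representative $v\in L$, and $v\notin2\Lambda$ because $\nu$ is injective. Dividing by an odd integer, we may assume that $v$ is primitive. Since $v\cdot v=0$, we can compress $G$ using $\gamma$ and $v$. We get $G_1=\partial C_1$ and $C_0\cup C_1\cong C$.

\emph{Case 3: $L$ has a free summand.} Let $x$ generate such a summand. We do surgery on the sphere given by Lemma~\ref{lem:sphere}, and we set $C_1=C$.

In Cases 2 and 3, put $L_1=L/A\subset A^\perp/A=\Lambda(G_1)$. Then $L_1=L_1^\perp$ and (a) holds for $L_1$. A class in the kernel of $H_1(G_1;\ZZ_2)\to H_1(C_1;\ZZ_2)$ is represented by a cycle outside the surgery region, and this cycle also vanishes in $H_1(C;\ZZ_2)$. So (b) holds for $L_1$ by Lemma~\ref{lem:surgery}(3). Moreover $\ks(N_1)=0$, since $\ks$ is a bordism invariant. By induction $(N_1,G_1)$ bounds a pair $(W_1,C_1)$ as in the statement, with branched cover $Z_1$.

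Let $W=U\cup W_1$. The assertion about $\pi_1(W-C)$ follows from Lemma~\ref{lem:surgery}(1) and the Seifert--Van Kampen theorem. Let $\widetilde U\subset Z$ be the branched cover of $U$. By Lemma~\ref{lem:surgery}(2), $H_*(\widetilde U,Y)$ is $A$ in degree three and zero otherwise. By excision $H_*(Z,\widetilde U)=H_*(Z_1,\partial Z_1)$. The sequence of the triple $(Z,\widetilde U,Y)$ gives the required vanishing, together with an exact sequence
\[
0\longrightarrow A\longrightarrow H_3(Z,Y)\longrightarrow L/A\longrightarrow0.
\]
The boundary map $H_3(Z,Y)\to\Lambda$ restricts to the inclusion of $A$, and it induces the inclusion $L/A\subset\Lambda/A=H_2(\widetilde U)$. It is therefore an isomorphism onto $L$.
\end{proof}

\section{Proof of the classification via the $s$-cobordism theorem}\label{sec:proof}

Let $F\subset M$ and $F'\subset M'$ be $\ZZ_2$-surfaces, with branched covers $X,X'$ and lattices $\Lambda,\Lambda'$. We assume either that both pairs are closed, or that both have boundary $(S^3,K)$ for the same knot $K$.

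In the second case we identify $\partial X$ and $\partial X'$ with the double branched cover $\Sigma$ of $K$, a rational homology sphere. The dual lattice $\Lambda^*=H_2(X,\Sigma)\subset\Lambda\otimes\QQ$ has a boundary map $\partial\colon\Lambda^*\to H_1(\Sigma)$, which is onto with kernel $\Lambda$. An isometry $\varphi\colon\Lambda\to\Lambda'$ extends to the dual lattices, and we say that it is \emph{trivial on the boundary} if $\partial'\varphi=\partial$. For closed pairs, all conditions referring to the boundary are to be omitted.

\begin{thm}\label{thm:precise}
Let $f\colon F\to F'$ be a homeomorphism which is the identity on $K$, and let $\varphi\colon\Lambda\to\Lambda'$ be a $T$-equivariant isometry which is trivial on the boundary. The following are equivalent.
\begin{enumerate}
\item The map $f$ extends to an orientation preserving homeomorphism $M\to M'$ which is the identity on $S^3$ and has a lift $X\to X'$ inducing $\varphi$.
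\item We have $\ks(M)=\ks(M')$, and $\nu'\circ f_*=\varphi\circ\nu$ on $H_1(F;\ZZ_2)$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2). For the converse, the closed case reduces to the bounded one. Indeed, $f$ extends to an orientation preserving homeomorphism between standard ball pairs around a point of $F$ and its image, and we remove these balls. So assume that the common boundary is $(S^3,K)$.

Put $N=M\cup-M'$ and $G=F\cup F'$. By the Seifert--Van Kampen theorem $G$ is a $\ZZ_2$-surface, and $\ks(N)=0$. The branched cover is $Y=X\cup_\Sigma-X'$. The exact sequence of the pair $(Y,\Sigma)$ gives
\[
\Lambda(G)=\{(a,a')\in\Lambda^*\oplus\Lambda'^*:\partial a+\partial'a'=0\},
\]
with the form $(a,a')\cdot(b,b')=a\cdot b-a'\cdot b'$. Since $\varphi$ is trivial on the boundary, this lattice contains the $T$-invariant isotropic sublattice
\[
L=\{(a,-\varphi a):a\in\Lambda^*\}.
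\]
By subtracting an element of $L$ we can make either coordinate of $(a,a')$ vanish, and the other coordinate then lies in the kernel of the boundary map. Hence, as modules,
\begin{equation}\label{eq:split}
\Lambda(G)=\Lambda\oplus L=\Lambda'\oplus L.
\end{equation}
So $L$ is primitive of half rank, and $L=L^\perp$. By Lemma~\ref{lem:viro}(1) we have $\ker(1-T)=\im(1+T)$ on $\Lambda(G)$, and therefore also on its direct summand $L$. Thus $L$ has no trivial summand, which is condition (a) of Proposition~\ref{prop:bounding}.

Let $C=F\times I$. This is a nonorientable handlebody, since $F$ is a M\"obius band with further bands attached. We insert a collar $(S^3,K)\times I$ between the two halves of $(N,G)$, and identify $\partial C$ with $G$ by the identity on $F\times\{0\}\cup K\times I$ and by $f$ on $F\times\{1\}$. The kernel of $H_1(G;\ZZ_2)\to H_1(C;\ZZ_2)$ consists of the classes $\gamma+f_*\gamma$. If $v\in\Lambda$ represents $\nu(\gamma)$, then by hypothesis $\varphi v$ represents $\nu'(f_*\gamma)$, and so does $-\varphi v$. Hence $(v,-\varphi v)\in L$ represents $\nu(\gamma+f_*\gamma)$. This is condition (b).

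Proposition~\ref{prop:bounding} gives a pair $(W,F\times I)$, which we regard as a cobordism from $(M,F)$ to $(M',F')$ relative to the boundary. Its branched cover $Z$ has $H_2(Z)=\Lambda(G)/L$ and no other reduced homology. By \eqref{eq:split}, both inclusions $X\subset Z$ and $X'\subset Z$ are homology isomorphisms. Since $(a,0)\equiv(0,\varphi a)$ modulo $L$, the resulting map $\Lambda\to H_2(Z)\to\Lambda'$ is $\varphi$.

Let $V$ be the exterior of $F\times I$ in $W$. It is a cobordism between the exteriors $E$ and $E'$, and all three spaces have fundamental group $\ZZ_2$, generated by a meridian. The normal disk bundle and circle bundle of $F\times I$ are products of the corresponding bundles over $F$ with $I$. The Mayer--Vietoris sequence therefore gives, for the universal covers,
\[
H_*(\widetilde V,\wE)\cong H_*(Z,X)=0,
\]
and similarly for $E'$. Thus $V$ is an $h$-cobordism, with a product structure on the remaining part of its boundary.

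The Whitehead group of $\ZZ_2$ vanishes and finite groups are good. By the five-dimensional $s$-cobordism theorem \cite[Theorem~7.1A]{FQ}, the product structure extends over $V$. Adding back the disk bundle, we obtain $(W,C)\cong(M,F)\times I$. At the top end this is the homeomorphism required in (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The conditions are clearly necessary. Conversely, let $\varphi$ be an equivariant isometry. By Lemma~\ref{lem:viro}, the map $\nu'^{-1}\varphi\,\nu\colon H_1(F;\ZZ_2)\to H_1(F';\ZZ_2)$ is an isomorphism preserving the intersection forms. In particular $F$ and $F'$ are homeomorphic. Every automorphism of the mod $2$ intersection form of a closed nonorientable surface is induced by a homeomorphism \cite{MP, GP}. Hence $\nu'^{-1}\varphi\,\nu=f_*$ for some homeomorphism $f\colon F\to F'$, and Theorem~\ref{thm:precise} applies.
\end{proof}

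\begin{proof}[Proof of Theorem~\ref{thm:main}]
Surjectivity is Corollary~\ref{cor:existence}. For surfaces in $S^4$ we have $T=-1$, so every isometry is equivariant. By Theorem~\ref{thm:general}, surfaces with isometric forms are related by an orientation preserving homeomorphism of $S^4$. Such a homeomorphism is isotopic to the identity, by the stable homeomorphism theorem \cite[Chapter~8]{FQ} and the Alexander trick.
\end{proof}

Taking $F=F'$ in Theorem~\ref{thm:precise} determines the extendable mapping classes.

\begin{cor}\label{cor:extend}
A homeomorphism of a $\ZZ_2$-surface $F\subset S^4$ extends to an orientation preserving homeomorphism of $S^4$ if and only if its action on $H_1(F;\ZZ_2)\cong\Lambda/2\Lambda$ lifts to an isometry of $\Lambda$. \qed
\end{cor}

\begin{rem}
For the connected sum of $h$ copies of $P_+$, the isometries of $\Lambda$ are the signed permutations. So a homeomorphism extends exactly when it permutes the mod $2$ classes $c_1,\dots,c_h$ of the cores of the summands. For $h\le5$ this is the same as preserving the Guillou--Marin quadratic form. For $h\ge6$ it is stronger: the transvection along $c_1+\dots+c_6$ preserves that form and is not a permutation. Thus, in exactly the range not covered by \cite{COP, Pen}, an identification of two surfaces which matches their quadratic forms need not extend to $S^4$. It has to be chosen using the integral lattice.
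\end{rem}

For surfaces in $D^4$, the Alexander trick turns the homeomorphism of Theorem~\ref{thm:precise} into an isotopy relative to the boundary. Here is the simplest consequence.

\begin{cor}
Let $K$ be a knot whose determinant $d$ is $1$ or a prime power. Up to topological isotopy relative to the boundary, $K$ bounds at most two M\"obius bands in $D^4$ with knot group $\ZZ_2$, namely at most one for each of the forms $\langle d\rangle$ and $\langle-d\rangle$.
\end{cor}

\begin{proof}
The lattice of such a M\"obius band has rank one, with $T=-1$ and $|\Lambda^*/\Lambda|=d$. Suppose that two of them have the same form, and let $\varphi$ be an isometry. It induces an automorphism of $H_1(\Sigma)\cong\ZZ/d\ZZ$ preserving the linking form, that is, multiplication by a square root of $1$. As $d$ is $1$ or an odd prime power, this root is $\pm1$. So one of $\pm\varphi$ is trivial on the boundary. Any homeomorphism of the M\"obius bands which is the identity on $K$ satisfies condition (2) of Theorem~\ref{thm:precise}, since $H_1(F;\ZZ_2)\cong\ZZ_2$.
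\end{proof}

\end{document}
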